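\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\EE}{{\mathbf E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cok}{cok}
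\DeclareMathOperator{\Tr}{Tr}

\title{Class groups of wild cyclic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\FF_q$ be any finite field and let $p$ be its characteristic.
Let $L$ vary over the cyclic extensions of $\FF_q(t)$ of degree $p^n$, ordered by conductor.
The main theorem says that the $p$-class group of $L$, taken over $\ZZ_p[\zeta_{p^n}]$ and multiplied by $1-\zeta_p$, has a Cohen--Lenstra limiting distribution.
For $n=1$ this settles the analogue of Gerth's conjecture for Artin--Schreier extensions.
In particular, it gives the large genus distribution of $2J(\FF_q)[2^\infty]$ for hyperelliptic Jacobians $J$ in characteristic $2$.
\end{abstract}

\section{Introduction}

The subject of this paper is the $p$-part of the class group of a cyclic extension of $K=\FF_q(t)$ of degree $p^n$, where $p$ is the characteristic of $K$.
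We present the part of this group which genus theory does not explain as the cokernel of a matrix, Proposition \ref{Pmatrix}.
We then show that, as the extension varies, the matrix is sufficiently random modulo the maximal ideal, Proposition \ref{Pfirst}, and modulo each power of that ideal, Proposition \ref{Phigher}.

Let $\zeta$ be a primitive $p^n$th root of unity in characteristic $0$, and put
\[\Lambda=\ZZ_p[\zeta],\qquad \pi=\zeta-1,\qquad e=p^{n-1}.\]
A {\it character} is a continuous homomorphism $\chi:\Gal(K^{\rm sep}/K)\to\langle\zeta\rangle$; it cuts out a cyclic extension $L_\chi/K$.
Fix a set $S$ of $\nu\geq0$ places of $K$.
Let $\Cl_S(L_\chi)$ be the quotient of the divisor class group $\Pic(L_\chi)$ by the classes of the places above $S$, and let
\[M_\chi=\Cl_S(L_\chi)\otimes_{\ZZ[\Gal(L_\chi/K)],\,\chi}\Lambda .\]
The three propositions combine to give (see Theorem \ref{Tdistribution}):

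\begin{theorem}\label{Tmain}
Let $M$ be a finite $\Lambda$-module.
Consider the characters $\chi$ whose conductor has degree $N$ and for which every place of $S$ splits completely in $L_\chi$.
As $N\to\infty$ (through even values if $p^n=2$), the proportion of these with $\pi^eM_\chi\simeq M$ tends to
\[\frac{1}{|M|^{\nu}\,|\Aut_\Lambda(M)|}\prod_{i>\nu}(1-p^{-i}).\]
\end{theorem}

The field $\FF_q$ is fixed and arbitrary.
The case $S=\emptyset$ describes the rational points of Jacobians, Corollary \ref{Cjacobian}, and the case $S=\{\infty\}$ describes the ideal class groups of real extensions.

For cyclic number fields of prime degree, a law of this form was conjectured by Gerth \cite{Ge1,Ge2}, extending \cite{CL}.
It was proved by Smith for imaginary quadratic fields \cite{Sm1} and, under GRH, by Koymans and Pagano in odd degree \cite{KP}; see \cite{Sm2} for the general form of Smith's method.
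For $n>1$, the module $\pi^eM_\chi$ was singled out by Liu \cite{Liu}.
She conjectures the corresponding distribution in characteristic different from $p$, and proves a weighted version of its moments in a large $q$ limit.
For $4$-ranks of hyperelliptic Jacobians in odd characteristic, see \cite{GL}.

In characteristic $p$ the question has been open; the survey \cite{El} describes the $p$-part of class groups in that setting as mostly mysterious.
Genus theory and the R\'edei matrix for cyclic function fields of prime degree are developed in \cite{Wi} and, for Artin--Schreier extensions, in \cite{HL}.
Infinite families of Artin--Schreier extensions with prescribed class group ranks are constructed in \cite{YL}.
To our knowledge, no limiting distribution beyond the first R\'edei matrix was known in the wild case.

The paper is arranged as follows: Section \ref{Sframework} fixes generators for the local and global Galois groups;
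Section \ref{Scharacters} describes the ramification of a typical character;
Section \ref{Spresentation} constructs the matrix and computes its iterated differences;
and Section \ref{Smain} contains the equidistribution results.
Artin--Schreier examples appear in Section \ref{Sexamples}.

Two ideas in the proof are due to Smith \cite{Sm1}: the successive ranks form a Markov chain, and an iterated difference of the $k$th layer is governed by a Frobenius element in a fixed $p$-extension.
What is special to wild ramification is that the characters ramified at a single place with bounded jump form a very large group.
We take differences inside such groups, so the branch locus does not move and the Cauchy--Schwarz inequality can replace Smith's combinatorics of grids of primes.
The use of Fox derivatives to present class groups follows the analogy with links in \cite{Mo}.

\section{Framework}\label{Sframework}

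Here we collect the class field theory and the form of the Chebotarev theorem that are used later.
Implied constants may depend on $q$, $n$ and $S$.
The distance between probability distributions is the total variation distance.

\subsection{Local Galois groups}\label{Slocal}

For a place $P$ of $K$, write $K_P=\FF_P((\varpi))$ and $|P|=|\FF_P|$, and let $U_P^j=1+\varpi^j\FF_P[[\varpi]]$.
Let $\Gamma_P$ be the Galois group of the maximal $p$-extension of $K_P$, with inertia group $I_P$ and upper ramification groups $\Gamma_P^j$.
Reciprocity identifies $\Gamma_P^{\rm ab}$ with $\varpi^{\ZZ_p}\times U_P^1$ and maps $\Gamma_P^j$ onto $U_P^j$ for $j\geq1$ \cite[XV, \S2]{Se:lf}.

Let $j$ run over the positive integers prime to $p$ and let $\omega$ run over an $\FF_p$-basis of $\FF_P$.
For fixed $j$ and $i\geq 0$, the elements $(1+\omega\varpi^j)^{p^i}$ give a basis of $U_P^{jp^i}/U_P^{jp^i+1}$.
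Hence the elements $1+\omega\varpi^j$ form a topological $\ZZ_p$-basis of $U_P^1$.
Choose a lift $x_{j,\omega}\in\Gamma_P^j$ of $1+\omega\varpi^j$, and let $X_P$ be the set of these lifts.
Choose also a Frobenius lift $F_P\in\Gamma_P$.

By the Burnside basis theorem, $F_P$ and $X_P$ generate $\Gamma_P$ topologically.
The quotient of $\Gamma_P$ by the closed normal subgroup generated by $X_P$ is procyclic and surjects onto $\Gamma_P/I_P\simeq\ZZ_p$.
So that normal subgroup is $I_P$.

\subsection{The global Galois group}\label{Sglobal}

Let $\Gamma$ be the Galois group of the maximal $p$-extension of $K$.
For each $P$ there is a homomorphism $\Gamma_P\to\Gamma$, defined up to conjugacy.
We choose one, and use the same names for elements of $\Gamma_P$ and their images.
Since $\Pic^0(K)=0$ and $p\nmid|\FF_q^*|$, class field theory gives an exact sequence
\begin{equation}\label{Ecft}
1\to\prod_PU_P^1\to\Gamma^{\rm ab}\xrightarrow{\deg}\ZZ_p\to0.
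\end{equation}

\begin{lemma}\label{Lfree}
Let $P_0$ be a place of degree prime to $p$ and let $\phi=F_{P_0}$.
Then $\Gamma$ is the free pro-$p$ group on $X=\{\phi\}\cup\bigcup_PX_P$.
\end{lemma}

\begin{proof}
The set $X$ converges to $1$, because a finite extension is ramified at finitely many places and has finitely many jumps.
By (\ref{Ecft}), it gives a basis of the Frattini quotient of $\Gamma$.
The group $\Gamma$ is free since $K$ has characteristic $p$ \cite[II, \S2.2]{Se:gc}, and so $X$ is a free basis \cite[I, \S4.2]{Se:gc}.
\end{proof}

Cocycles are continuous and satisfy $c(gg')=c(g)+g\,c(g')$.
By Lemma \ref{Lfree}, for each $x\in X$ there is a unique cocycle $\partial_x:\Gamma\to\ZZ_p[[\Gamma]]$, the {\it Fox derivative}, which takes the value $1$ at $x$ and $0$ on the rest of $X$.
A continuous function $h$ from $\Gamma$ to a finitely generated $\ZZ_p$-module extends linearly to $\ZZ_p[[\Gamma]]$, so $h(\partial_xg)$ is defined.
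Suppose $\Gamma$ acts on a $\Lambda$-module through $\chi$, and $w_x$ are elements of the module, almost all zero.
Then the cocycle with values $w_x$ on $X$ is
\begin{equation}\label{Efox}
g\mapsto\sum_{x\in X}\chi(\partial_xg)\,w_x .
\end{equation}

\subsection{Frobenius elements of random places}

\begin{lemma}\label{Lcheb}
Let $\CG$ be a finite quotient of $\Gamma$ which is generated by inertia groups, and let $\gamma$ be the genus of the corresponding field.
Remove a set of $s$ places which contains the ramified ones, and choose $P$ uniformly among the remaining places of degree $d$.
Then a uniformly random conjugate of the image of $F_P$ in $\CG$ is within distance $O((\gamma+|\CG|+s)q^{-d/2})$ of uniform.
\end{lemma}

\begin{proof}
The extension has constant field $\FF_q$, since inertia generates $\CG$.
By \cite[Prop.\ 6.4.8]{FJ}, the number of unramified places of degree $d$ with Frobenius in a conjugacy class $C$ is
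\[\frac{|C|}{|\CG|}\cdot\frac{q^d}{d}\Bigl(1+O\bigl((\gamma+|\CG|)q^{-d/2}\bigr)\Bigr).\]
Removing $s$ places changes the distribution by $O(sdq^{-d})$.
\end{proof}

\section{Wild cyclic characters}\label{Scharacters}

We next count characters and describe how a typical one is ramified.
The counts are known, see \cite{La}, but we include the short arguments in the form that we need.

\subsection{Local characters and their jumps}

The {\it jump} of a nontrivial character $a:U_P^1\to\langle\zeta\rangle$ is the largest $u$ with $a(U_P^u)\neq1$.
Its conductor exponent is $u+1$.
By Section \ref{Slocal},
\begin{equation}\label{Ejump}
u=\max\{jp^i \ | \ a(x_{j,\omega})^{p^i}\neq1\text{ for some }\omega\}.
\end{equation}
This is the multiplicative version of the formula for the last upper jump of a Witt vector in standard form; see \cite{Sch} and \cite[\S3.3]{OP}.
Let $\CA_P(u,m)$ be the group of characters of $U_P^1/U_P^{u+1}$ of order dividing $p^m$, for $0\leq m\leq n$.

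\begin{lemma}\label{Llocal}
\begin{description}
\item{(i)} The group $\CA_P(u,m)$ has order $|P|^{u-\lfloor u/p^m\rfloor}$.
\item{(ii)} Suppose $\CA_P(u,m)$ has an element of jump $u$ and order $p^m>1$.
Then the proportion of such elements is at least $1-2/|P|$.
Also, $\CA_P(u,m)$ contains every character of order dividing $p^m$ which is trivial on the $x_{j,\omega}$ with $j>1$.
\item{(iii)} A character of jump $1$ has order $p$, and a character of jump $e$ has order $p^n$.
\end{description}
\end{lemma}

\begin{proof}
By (\ref{Ejump}), the group is defined by the conditions $a(x_{j,\omega})^{p^i}=1$ whenever $i\geq m$ or $jp^i>u$.
There are $u-\lfloor u/p^m\rfloor$ integers $jp^i\leq u$ with $i<m$, which gives (i).
In (ii), the subgroups $\CA_P(u-1,m)$ and $\CA_P(u,m-1)$ are proper, so they have index at least $|P|$ by (i).
Also $u\geq p^{m-1}$ by (\ref{Ejump}), which gives the last claim of (ii).
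Part (iii) follows from (\ref{Ejump}).
\end{proof}

\subsection{The ramification of a typical character}

Let $\CF(N)$ be the set of characters which are unramified at $S$ and whose conductor has degree $N$.
From now on, $N$ is even if $p^n=2$.

\begin{lemma}\label{Lcount}
There is a constant $C>0$ such that $|\CF(N)|\sim CN^{p^n-2}q^N$.
\end{lemma}

\begin{proof}
By (\ref{Ecft}), the series $Z(y)=\sum_N|\CF(N)|y^N$ equals $p^n\prod_{P\notin S}Z_P(y)$, where $Z_P$ counts the characters of $U_P^1$ by the degree of the conductor.
By Lemma \ref{Llocal}(i), on some disc of radius greater than $1/q$,
\[Z_P(y)=1+\sum_{j=2}^{p^n}|P|^{-1}(qy)^{j\deg P}+O(|P|^{-3/2}).\]
Compare this with $\prod_P(1-|P|^{-1}w^{\deg P})=(1-w)(1-w/q)$ at $w=(qy)^j$.
It follows that $Z(y)\prod_{j=2}^{p^n}(1-(qy)^j)$ is holomorphic on a disc of radius greater than $1/q$ and is positive at $1/q$.
So $Z$ has a pole of order $p^n-1$ at $1/q$.
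If $p^n>2$, its other poles on $|y|=1/q$ have smaller order.
If $p^n=2$, all jumps are odd and $Z$ is an even function.
\end{proof}

For $\chi\in\CF(N)$, let $\Sigma$ be the set of ramified places and let $s=|\Sigma|$.
For $P\in\Sigma$, let $u_P$ and $p^{m_P}$ be the jump and the order of $\chi|_{U_P^1}$.
The {\it shape} of $\chi$ is the multiset of triples $(\deg P,u_P,m_P)$.

\begin{notation}
Put $D=(\log N)^5$.
A place is {\it large} if its degree exceeds $D$, and {\it small} otherwise.
A shape is {\it good} if:
\begin{description}
\item{(a)} $s\leq(\log N)^2$;
\item{(b)} the number $s_0$ of small places in $\Sigma$ is at most $(\log N)^{1/2}$;
\item{(c)} for each $u\in\{1,e\}$, at least $\frac15\log N$ large places of degree prime to $p$ have jump $u$.
\end{description}
\end{notation}

\begin{lemma}\label{Lshape}
The proportion of $\chi\in\CF(N)$ whose shape is good tends to $1$.
\end{lemma}

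\begin{proof}
Prescribe nontrivial local characters at some places outside $S$, with conductors of total degree $h$.
By (\ref{Ecft}), the elements of $\CF(N)$ with these restrictions are equinumerous with the elements of $\CF(N-h)$ which are unramified at those places.
By Lemma \ref{Lcount}, $|\CF(N-h)|\ll q^{-h}|\CF(N)|$, and so
\begin{equation}\label{Eramified}
\Pr(P\in\Sigma)\ll\sum_{u\geq1}|P|^{-1-\lfloor u/p^n\rfloor}\ll|P|^{-1}.
\end{equation}
Thus $s$ has mean $O(\log N)$ and $s_0$ has mean $O(\log\log N)$.
Markov's inequality gives (a) and (b).

Let $u\in\{1,e\}$, and consider the places with degree in $(D,\sqrt N]$ and prime to $p$.
Such a place has $|P|^u-|P|^{u-1}$ local characters of jump $u$.
For $h=O(\sqrt N)$ we have $|\CF(N-h)|\sim q^{-h}|\CF(N)|$ uniformly.
Together with (\ref{Eramified}) for $\CF(N-h)$, this gives, uniformly for $P\neq Q$,
\[\Pr(u_P=u)\sim|P|^{-1},\qquad\Pr(u_P=u_Q=u)\sim|P|^{-1}|Q|^{-1}.\]
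So the number of these places with jump $u$ has mean asymptotic to $\frac12(1-\frac1p)\log N\geq\frac14\log N$, and has variance $o((\log N)^2)$.
Chebyshev's inequality gives (c).
\end{proof}

\section{A presentation of the class group}\label{Spresentation}

In this section the branch locus is fixed.
We find a relation matrix for $\pi^eM_\chi$ and study its dependence on $\chi$.

\subsection{The relation matrix}

Let $\Sigma$ be a finite set of places disjoint from $S$, with integers $1\leq m_P\leq n$ for $P\in\Sigma$.
Suppose $P_0\in\Sigma$ has degree prime to $p$ and $m_{P_0}=n$, and use the basis $X$ of Lemma \ref{Lfree}.
Put
\[\Sigma'=\Sigma\setminus\{P_0\},\qquad\Sigma^+=\Sigma'\cup S,\qquad\zeta_P=\zeta^{p^{n-m_P}}.\]
Then $\zeta_P-1$ divides $\pi^e$, and generates the same ideal when $m_P=1$.
We consider the characters $\chi$ which are unramified outside $\Sigma$ and satisfy $\chi(I_P)\subset\langle\zeta_P\rangle$ for $P\in\Sigma$.

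Let $z=(z_P)\in\langle\zeta\rangle^{\Sigma^+}$.
A place $Q\in\Sigma'$ is of the {\it first kind} if $z_Q\in\langle\zeta_Q\rangle$, and then we put $\delta_Q=\zeta_Q-1$.
Otherwise it is of the {\it second kind}, and we put $\delta_Q=z_Q-1$.
In both cases $\delta_Q$ divides $\zeta_Q-1$ and $z_Q-1$.
Define a matrix over $\Lambda$, with rows indexed by $\Sigma^+$ and columns by $\Sigma'$, by
\begin{equation}\label{Ematrix}
A^z(\chi)_{PQ}=\sum_{x\in X_Q}\frac{\chi(x)-1}{\delta_Q}\,\chi(\partial_xF_P)\;-\;{\bf 1}_{P=Q}\,\frac{z_Q-1}{\delta_Q}.
\end{equation}
Let $z(\chi)=(\chi(F_P))_{P\in\Sigma^+}$ and $A=A^{z(\chi)}(\chi)$.
Let $\bar A$ be the reduction of $A$ modulo $\pi$, and let $\cok(A)$ be the quotient of $\Lambda^{\Sigma'}$ by the span of the rows of $A$.

\begin{proposition}\label{Pmatrix}
Suppose that $\chi(I_P)=\langle\zeta_P\rangle$ for all $P\in\Sigma$ and that $S$ splits completely in $L_\chi$.
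Suppose that the rows of $\bar A$ indexed by $\Sigma_2=S\cup\{P\in\Sigma' \ | \ m_P\geq2\}$ are linearly independent.
Then $\pi^eM_\chi\simeq\cok(A)$.
\end{proposition}

\begin{proof}
Let $\Gamma$ act on $W={\rm Frac}(\Lambda)/\Lambda$ through $\chi$, and let $\Delta=\ker\chi$.
Let $\CH'$ be the module of Galois equivariant homomorphisms $\Pic(L_\chi)\to W$.
By class field theory, these are the equivariant homomorphisms $h:\Delta\to W$ which vanish on every $I_P\cap\Delta$.
The submodule $\CH$ defined by $h(F_P)=0$ for $P\in S$ is $\Hom_\Lambda(M_\chi,W)$.
Let $\mathfrak P_0$ be the unique place above $P_0$.
Let $\CH'_0\subset\CH'$ consist of the $h$ with $h(\mathfrak P_0)=0$, that is, with $h(\Gamma_{P_0}\cap\Delta)=0$.

For $v\in W^{\Sigma'}$, let $c_v:\Gamma\to W$ be the cocycle with
\[c_v(x)=\frac{\chi(x)-1}{\delta_Q}\,v_Q\qquad(x\in X_Q,\ Q\in\Sigma')\]
which vanishes on the rest of $X$.
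It vanishes on $\Gamma_{P_0}$, and on $I_P$ for $P\notin\Sigma$.
By (\ref{Efox}), $c_v(F_P)=(Av)_P$ for $P\in S$.
We claim that
\begin{equation}\label{Eselmer}
\CH'_0=\{c_v|_\Delta \ | \ (\zeta_P-1)(Av)_P=0\text{ for all }P\in\Sigma'\}.
\end{equation}

To see this, let $P\in\Sigma'$ and choose any $w_P\in W$ with $\delta_Pw_P=v_P$.
The cocycle $c'(g)=c_v(g)-(\chi(g)-1)w_P$ on $\Gamma_P$ vanishes on $X_P$, and $c'(F_P)=(Av)_P$.
If $c'$ vanishes on $I_P$, then its values lie in $W^{I_P}=W[\zeta_P-1]$.
Conversely, if $c'(F_P)\in W^{I_P}$, then all values of $c'$ lie in $W^{I_P}$.
In that case $c'|_{I_P}$ is a $\Gamma_P$-equivariant homomorphism which kills $X_P$, so it is zero.
Thus $c'$ vanishes on $I_P$ exactly when $(\zeta_P-1)(Av)_P=0$.
Since $c'=c_v$ on $I_P\cap\Delta$, the right side of (\ref{Eselmer}) is contained in the left.

Now let $h\in\CH'_0$.
As $\Gamma=\Delta\Gamma_{P_0}$, the rule $c(gg')=h(g)$ for $g\in\Delta$ and $g'\in\Gamma_{P_0}$ defines a cocycle on $\Gamma$.
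It vanishes on $\Gamma_{P_0}$ and on $I_P$ for $P\notin\Sigma$.
For $P\in\Sigma'$, its restriction to $I_P$ factors through the nontrivial cyclic group $\langle\zeta_P\rangle$.
Since $W$ is divisible, that restriction is $g\mapsto(\chi(g)-1)w_P$ for some $w_P$.
Then $c=c_v$ with $v_P=\delta_Pw_P$, and (\ref{Eselmer}) follows from the previous paragraph.

Consider the map $v\mapsto c_v|_\Delta$ on $\ker A\subset W^{\Sigma'}$.
We show that it is injective and that its image is $\pi^e\CH$.

Suppose $Av=0$ and $c_v|_\Delta=0$. Then $c_v=0$.
If $P$ is of the first kind, then $(\chi(x)-1)/\delta_P$ is a unit for some $x\in X_P$, so $v_P=0$.
If $P$ is of the second kind, then $v_P=c_v(F_P)-(Av)_P=0$.

Given $v\in\ker A$, choose $v'$ with $\pi^ev'=v$, so that $\pi^e$ kills $Av'$.
By the hypothesis on $\bar A$, the rows indexed by $\Sigma_2$ map $W[\pi^e]^{\Sigma'}$ onto $W[\pi^e]^{\Sigma_2}$.
So we can adjust $v'$ to have $(Av')_P=0$ for $P\in\Sigma_2$.
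The other rows have $m_P=1$.
Hence $c_{v'}|_\Delta\in\CH$ by (\ref{Eselmer}), and $c_v|_\Delta\in\pi^e\CH$.

Finally, let $h\in\CH$.
The place $\mathfrak P_0$ is Galois invariant, so $h(\mathfrak P_0)\in W[\pi]$.
Its degree is prime to $p$, so there is an $h_1\in\CH'$ which factors through the degree map, is killed by $\pi$, and agrees with $h$ at $\mathfrak P_0$.
Write $h-h_1=c_{v'}|_\Delta$ as in (\ref{Eselmer}).
For $P\in S$ we have $(Av')_P=-h_1(F_P)\in W[\pi]$.
Therefore $\pi^ev'\in\ker A$, and it maps to $\pi^eh$.

We have shown that $\Hom_\Lambda(\cok(A),W)=\ker A\simeq\pi^e\CH$.
The module $M_\chi$ is finite, and a finite $\Lambda$-module is isomorphic to its $W$-dual, so the proposition follows.
\end{proof}

For $Q\in\Sigma'$, define a homomorphism $\bar\chi_Q:\Gamma\to\FF_p$ as follows.
If $x\in X_Q$ and $\chi(x)=\zeta_Q^i$, then $\bar\chi_Q(x)=i\bmod p$, and $\bar\chi_Q$ vanishes on the rest of $X$.
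Reducing (\ref{Ematrix}) modulo $\pi$ gives:

\begin{lemma}\label{Lredei}
\begin{description}
\item{(i)} If $Q$ is of the second kind, the only nonzero entry in column $Q$ of $\bar A$ is $\bar A_{QQ}=-1$.
\item{(ii)} If $Q$ is of the first kind and $\chi(F_Q)=\zeta_Q^i$, then $\bar A_{PQ}=\bar\chi_Q(F_P)-{\bf 1}_{P=Q}\,i$.
\end{description}
\end{lemma}

\subsection{Differences of the relation matrix}\label{Sdifferences}

Let $k\geq2$ and let $Q\in\Sigma'$ satisfy $m_Q=n$, so that $\delta_Q=\pi$ for every $z$.
Choose
\[a_1\in\CA_Q(e,n),\qquad a_2,\ldots,a_k\in\CA_{P_0}(e,n).\]
We regard $a_1$ as a character of $\Gamma$ which is trivial on $X\setminus X_Q$, and $a_2,\ldots,a_k$ as characters which are trivial on $X\setminus X_{P_0}$.
For any character $a$, define the homomorphism $\bar a:\Gamma\to\FF_p$ by $a\equiv1+\pi\bar a\bmod\pi^2$.
By (\ref{Ejump}), each $\bar a_i$ vanishes on the $x_{j,\omega}$ with $j>1$.
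Using the pointwise product of functions, put
\[\beta(g)=\sum_{x\in X_Q}\bar a_1(x)\,(\bar a_2\cdots\bar a_k)(\partial_xg)\in\FF_p\qquad(g\in\Gamma).\]
For a function $B$ of $\chi$, write $\nabla_aB(\chi)=B(\chi a)-B(\chi)$.

\begin{lemma}\label{Ldifference}
Fix $z$. Modulo $\pi^k$, the matrix $\nabla_{a_1}\cdots\nabla_{a_k}A^z(\chi)$ is zero outside column $Q$, and its $(P,Q)$ entry is $\pi^{k-1}\beta(F_P)$.
\end{lemma}

\begin{proof}
The characters $a_2,\ldots,a_k$ are trivial on $X_{Q'}$ for all $Q'\in\Sigma'$.
Also $\chi\prod_{i\geq2}(a_i-1)\equiv\pi^{k-1}\bar a_2\cdots\bar a_k\bmod\pi^k$ as functions on $\Gamma$.
Therefore
\[\nabla_{a_2}\cdots\nabla_{a_k}A^z(\chi)_{PQ'}\equiv\pi^{k-1}\sum_{x\in X_{Q'}}\frac{\chi(x)-1}{\delta_{Q'}}\,(\bar a_2\cdots\bar a_k)(\partial_xF_P)\bmod\pi^k.\]
If $Q'\neq Q$, the right side does not change when $\chi$ is multiplied by $a_1$.
If $Q'=Q$, use $\chi(x)(a_1(x)-1)/\pi\equiv\bar a_1(x)\bmod\pi$.
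\end{proof}

The next lemma shows that Lemma \ref{Lcheb} applies to $\beta$.

\begin{lemma}\label{Lgoverning}
Suppose that $\bar a_1\neq0$ and that $\bar a_2,\ldots,\bar a_k$ are linearly independent.
Then $\beta$ factors through a quotient $\CG$ of $\Gamma$, whose order depends only on $p$ and $k$, such that:
\begin{description}
\item{(i)} $\CG$ is generated by inertia groups, and $\beta$ takes each value equally often on $\CG$;
\item{(ii)} the corresponding field is unramified outside $\{P_0,Q\}$, and neither it nor $\beta$ depends on the choices made at other places;
\item{(iii)} the genus of this field is at most $|\CG|(\deg P_0+\deg Q)$.
\end{description}
\end{lemma}

\begin{proof}
Let $E=\FF_p[\epsilon_2,\ldots,\epsilon_k]/(\epsilon_2^2,\ldots,\epsilon_k^2)$.
Let $H\simeq\FF_p^{k-1}$ be the subgroup of $E^*$ generated by the $1+\epsilon_i$, and let $\CG=E\rtimes H$.
Define
\[\rho=\prod_{i=2}^k(1+\bar a_i\epsilon_i):\Gamma\to H,\qquad b(g)=\sum_{x\in X_Q}\bar a_1(x)\,\rho(\partial_xg)\in E.\]
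Then $\rho$ is a homomorphism and $b$ is a cocycle for it, so $(b,\rho):\Gamma\to\CG$ is a homomorphism.
The coefficient of $\epsilon_2\cdots\epsilon_k$ in $b$ is $\beta$.

\begin{description}
\item{(i)}
The image of $X_{P_0}$ generates $H$, and the image of $X_Q$ generates $\FF_p\subset E$.
Since $H$ spans $E$, these generate $\CG$.
The function $\beta$ is a nonzero linear form in the $E$-coordinate.

\item{(ii)}
The map $(b,\rho)$ is the unique homomorphism which is unramified outside $\{P_0,Q\}$ and has the given values on $\phi$, $X_{P_0}$ and $X_Q$.

\item{(iii)}
By the conductor-discriminant and Riemann--Hurwitz formulas, it suffices to show that the upper jumps at $P_0$ and $Q$ are at most $1$.
At $P_0$ this holds because $b$ vanishes on $\Gamma_{P_0}$ and each $\bar a_i$ has jump $1$.

At $Q$, the map $\rho$ cuts out an unramified $p$-extension $K'/K_Q$, with unit groups $U^j$.
Over $K'$ the cocycle $b$ is a homomorphism, so reciprocity makes it a $\Gal(K'/K_Q)$-equivariant map $b:U^1\to E$.
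It kills $U^j$ for large $j$.
Suppose $j\geq2$ and $b$ kills $U^{j+1}$.
If $p\mid j$, then $U^j/U^{j+1}$ is generated by $p$th powers, so $b$ kills $U^j$.

If $p\nmid j$, the images of the $x_{j,\omega}\in\Gamma_Q^j$ lie in $U^j$, have norms $1+\omega\varpi^j$, and are killed by $b$.
On $U^j/U^{j+1}$ the norm is the trace of residue fields, so it identifies the Galois coinvariants with $U_Q^j/U_Q^{j+1}$.
By Nakayama's lemma for the $p$-group $\Gal(K'/K_Q)$, these images generate $U^j/U^{j+1}$ as a Galois module.
So again $b$ kills $U^j$.
By descending induction, $b$ kills $U^2$.\qedhere
\end{description}
\end{proof}

\section{Main results}\label{Smain}

We now let $\chi$ vary.
After setting up the probability space, we study $A$ first modulo $\pi$ and then modulo $\pi^k$, and we deduce the distribution of $\cok(A)$.

\subsection{Sampling a character}\label{Ssampling}

Fix a good shape, and fix the small places of $\Sigma$ together with their local characters.
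All estimates below are uniform in these data, and $N$ is large enough that the places of $S$ are small.
Put the triples of the shape in some order.
Among the large places with jump $e$ and degree prime to $p$, designate one as $P_0$, and designate two disjoint sets $\CR$ and $\CC$ of others, each of size $\lfloor\frac1{11}\log N\rfloor$.
All these places have $m_P=n$ by Lemma \ref{Llocal}(iii).

By (\ref{Ecft}), a uniformly random $\chi\in\CF(N)$ with the fixed data is obtained as follows.
Choose distinct large places of the prescribed degrees uniformly.
At each of them, choose uniformly a local character of jump $u_P$ and order $p^{m_P}$.
Then choose $\chi(\phi)\in\langle\zeta\rangle$ uniformly.

We make two changes to this procedure.
First, at a large place we choose the local character uniformly in the whole group $\CA_P(u_P,m_P)$.
By Lemma \ref{Llocal}(ii), this moves the distribution by at most $2sq^{-D}=o(1)$, and (\ref{Ematrix}) still defines $A$.
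Second, we conjugate the maps $\Gamma_P\to\Gamma$ by independent Haar random elements of $\Gamma$.
This affects $A$ but not $\chi$.

\subsection{The relation matrix modulo $\pi$}

For $k\geq1$, let $r_k=r_k(A)$ be the dimension of $\pi^{k-1}\cok(A)/\pi^k\cok(A)$; it depends only on $A$ modulo $\pi^k$.
Let $\lambda(r\,|\,l)$ be the probability that a uniform $(l+\nu)\times l$ matrix over $\FF_p$ has rank $l-r$.
By the classical count of matrices of given rank, $\lambda(r\,|\,l)$ has a limit $\lambda(r)$ as $l\to\infty$.

\begin{proposition}\label{Pfirst}
The probability that $S$ splits completely is $p^{-n\nu}+o(1)$.
Conditionally on this event, $\Pr(r_1=r)=\lambda(r)+o(1)$, and the following hold with probability $1-o(1)$:
\begin{description}
\item{(i)} no nonzero vector in the right kernel of $\bar A$ vanishes on $\CC$, and no nonzero vector in the left kernel vanishes on $\CR$;
\item{(ii)} the rows of $\bar A$ indexed by $\Sigma_2$ are linearly independent.
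\end{description}
\end{proposition}

\begin{proof}
Call $\Sigma$ {\it generic} if, for each large $Q\in\Sigma$, no nonzero differential $df/f$ with poles in $(\Sigma\cup S)\setminus\{Q\}$ vanishes at $Q$.
Such a differential is determined by its residues, which lie in $\FF_p$.
So, given the other places, there are at most $p^{s+\nu}$ of them, each with $O(N)$ zeros.
Hence $\Sigma$ is generic with probability $1-O(sp^sNq^{-D/2})=1-o(1)$.

Let $\Sigma$ be generic and let $Q\in\Sigma$ be large.
Let $V_Q$ be the space of homomorphisms $\alpha:\Gamma\to\FF_p$ which are unramified outside $Q$ and trivial on $U_Q^2$.
We claim:
\begin{equation}\label{Eindependent}
\text{the forms $\alpha\mapsto\alpha(F_P)$, for $P\in(\Sigma\cup S)\setminus\{Q\}$, are linearly independent on $V_Q$.}
\end{equation}
Suppose $\sum c_P\alpha(F_P)=0$ on $V_Q$.
Taking $\alpha=\deg$ gives $\sum c_P\deg P\equiv0\bmod p$.
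So there is an $f\in K^*$, a unit at $Q$, whose divisor is congruent to $\sum c_PP$ modulo $p$.
By the reciprocity law, the local component at $Q$ of every $\alpha\in V_Q$ kills $f$.
Thus $f\in\FF_Q^*U_Q^2$, and $df/f$ vanishes at $Q$.
Its residues are the $c_P$, so these are zero.

Consider the array $\bar\chi_Q(F_P)$, for $P\in\Sigma^+$ and $Q\in\Sigma'$ with $P\neq Q$.
Its {\it corner}, where $P$ and $Q$ are both small, is determined by $P_0$ and the fixed data.
We reveal the rest in three stages.

First choose the large places of $\Sigma'$, one at a time.
The $\bar\chi_Q$ for small $Q$ define a quotient $\FF_p^{s_0}$ of $\Gamma$ which is generated by inertia and has genus at most $p^{s_0}N$.
By Lemma \ref{Lcheb}, the entries with $P$ large and $Q$ small are jointly within $O(sp^{s_0}Nq^{-D/2})=o(1)$ of uniform.

Next, assuming that $\Sigma$ is generic, choose the local characters at the large $Q\in\Sigma'$.
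By Lemma \ref{Llocal}(ii), $\bar\chi_Q$ is uniform on a group containing $\{\alpha\in V_Q \ | \ \alpha(\phi)=0\}$.
By (\ref{Eindependent}), the entries with $Q$ large are independent and uniform.

Last, choose the values of $\chi$ on $X_{P_0}\cup\{\phi\}$.
This leaves the array unchanged.
It multiplies $\chi$ by a uniform element $a$ of a group whose reductions $\bar a$ fill out $V_{P_0}$.
By (\ref{Eindependent}), the map $a\mapsto z(a)\in\langle\zeta\rangle^{\Sigma^+}$ is surjective modulo $p$th powers, and hence is surjective.
So $z(\chi)$ is uniform.

Up to an error $o(1)$, we may therefore assume that $z(\chi)$ and the entries outside the corner are uniform, mutually independent, and independent of the corner.
This gives the first assertion.
Condition on $z(\chi)_P=1$ for $P\in S$, and on the kinds of the places.
Let $\bar A_1$ be obtained from $\bar A$ by deleting the rows and columns of the second kind.
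By Lemma \ref{Lredei}(i), deleting the same coordinates maps the left and right kernels of $\bar A$ isomorphically onto those of $\bar A_1$.
The places with $m_P=n$ are of the first kind, so $\bar A_1$ has size $(l+\nu)\times l$ with $l\geq\frac15\log N-1$.
By Lemma \ref{Lredei}(ii), its entries which lie in a large row or a large column are uniform and independent, given the other entries.

The small columns of $\bar A_1$ are linearly dependent with probability at most $p^{2s_0-l}=o(1)$, and the same is true for a uniform matrix.
The large columns are uniform and independent of the small ones.
So the law of the rank of $\bar A_1$ is within $o(1)$ of that for a uniform matrix, which gives the law of $r_1$.
Adding the large columns one at a time shows that the columns outside $\CC$ are dependent with probability at most $p^{-|\CC|}+o(1)$.
In the same way, if $J$ is a set of large places of the first kind, then the rows outside $J$ are dependent with probability at most $p^{\nu-|J|}+o(1)$.
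Taking $J=\CR$ proves (i).

For (ii), take $J$ to be the set of large places of $\Sigma'$ of the first kind with $m_P=1$, which is disjoint from $\Sigma_2$.
The places with $m_P=1$ are of the first kind independently with probability $p^{1-n}$.
By condition (c) and Lemma \ref{Llocal}(iii), $|J|$ tends to infinity in probability.
\end{proof}

\subsection{The relation matrix modulo $\pi^k$}

Let $T$ be a $\Sigma^+\times\Sigma'$ matrix over $\FF_p$, chosen uniformly among those supported on $\CR\times\CC$ and independently of everything else.

\begin{proposition}\label{Phigher}
Fix $k\geq2$.
The distributions of $(z(\chi),A\bmod\pi^k)$ and $(z(\chi),A+\pi^{k-1}T\bmod\pi^k)$ are at distance $o(1)$.
\end{proposition}

\begin{proof}
Let $\CM$ be the product of $\langle\zeta\rangle^{\Sigma^+}$ with the additive group of $\Sigma^+\times\Sigma'$ matrices over $\Lambda/\pi^k$.
Let $\CM_0$ be the subgroup of elements $(1,\pi^{k-1}T)$.
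Fix $z$, and fix a complex character $\psi$ of $\CM$ which is nontrivial on $\CM_0$.
We bound the expectation of
\[\theta(\chi)=\psi\bigl(z(\chi),A^z(\chi)\bigr).\]

There are $P\in\CR$ and $Q\in\CC$ such that $\psi$ is nontrivial on the elements of $\CM_0$ supported at $(P,Q)$.
Given the places and the maps from the local Galois groups, the distribution of $\chi$ is invariant under $\CA_Q(e,n)$ and under $\CA_{P_0}(e,n)$.
If $a$ is uniform in one of these groups, the Cauchy--Schwarz inequality gives
\[|\EE\,\theta|^2\leq\EE\,|\EE_a\theta(\chi a)|^2=\EE\,\theta(\chi a)\overline{\theta(\chi)}.\]
Apply this $k$ times, with independent uniform $a_1,\ldots,a_k$ as in Section \ref{Sdifferences}.
The map $\chi\mapsto z(\chi)$ is a homomorphism, so it disappears after two differences.
By Lemma \ref{Ldifference},
\begin{equation}\label{Ecs}
|\EE\,\theta|^{2^k}\leq\EE\prod_{P'\in\Sigma^+}\psi_{P'}\bigl(\beta(F_{P'})\bigr),
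\end{equation}
where the $\psi_{P'}$ are additive characters of $\FF_p$ and $\psi_P$ is nontrivial.

Here $\bar a_1$ is uniform in a vector space of order $|Q|$, and $\bar a_2,\ldots,\bar a_k$ are uniform in one of order $|P_0|$.
So the hypothesis of Lemma \ref{Lgoverning} fails with probability $O_k(q^{-D})$.
When it holds, fix the $a_i$, the places other than $P$, and the maps from their local Galois groups.
By Lemma \ref{Lgoverning}(ii), this fixes $\beta$ and every factor in (\ref{Ecs}) with $P'\neq P$.
It remains to average $\psi_P(\beta(F_P))$ over the place $P$ and the conjugates of $F_P$.
By Lemmas \ref{Lcheb} and \ref{Lgoverning}, this average is $O_k(Nq^{-D/2})$.
Thus, uniformly in $z$ and $\psi$,
\[|\EE\,\theta|\leq\eta,\qquad\text{where }\eta=O_k\bigl((Nq^{-D/2})^{1/2^k}\bigr).\]

For $(z,B)\in\CM$, the events $(z(\chi),A)=(z,B)$ and $(z(\chi),A^z(\chi))=(z,B)$ coincide.
Adding a uniform element of $\CM_0$ to $(z(\chi),A^z(\chi))$ removes exactly the Fourier coefficients which are nontrivial on $\CM_0$.
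By Fourier inversion, the two distributions in the statement give masses to $(z,B)$ which differ by at most $\eta$.
Their distance is therefore at most $|\CM|\eta$.
This is $o(1)$, because $\log|\CM|=O_k((\log N)^4)$ by condition (a), while $D=(\log N)^5$.
\end{proof}

\subsection{The distribution of the class group}

One piece of linear algebra is needed to pass from matrices to ranks.

\begin{lemma}\label{Lmarkov}
Fix $k\geq2$ and a matrix $A$ satisfying Proposition \ref{Pfirst}(i).
Then $r_k(A+\pi^{k-1}T)=r'$ with probability $\lambda(r'\,|\,r_{k-1}(A))$.
\end{lemma}

\begin{proof}
Let $r=r_{k-1}(A)$.
There are invertible matrices $\Phi$ and $\Psi$ such that
\[\Phi A\Psi=\begin{pmatrix}B&0\\0&\pi^{k-1}B'\end{pmatrix},\]
where $B$ is square and diagonal with entries dividing $\pi^{k-2}$, and $B'$ has size $(r+\nu)\times r$.
Add $\pi^{k-1}\Phi T\Psi$, and then use the upper left block to clear the two off-diagonal blocks.
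The clearing changes the lower right block by a multiple of $\pi^{2(k-1)-(k-2)}=\pi^k$.
So $r_k(A+\pi^{k-1}T)$ is $r$ minus the rank of $\bar B'+T'$, where $T'$ is the lower right block of $\bar\Phi T\bar\Psi$.

The last $r+\nu$ rows of $\bar\Phi$ lie in the left kernel of $\bar A$, and the last $r$ columns of $\bar\Psi$ lie in the right kernel.
By hypothesis, they remain independent after restriction to $\CR$ and $\CC$ respectively.
Thus $T\mapsto T'$ is surjective, and $T'$ is uniform.
\end{proof}

We can now restate and prove Theorem \ref{Tmain}.

\begin{theorem}\label{Tdistribution}
Let $M$ be a finite $\Lambda$-module.
Among the $\chi\in\CF(N)$ for which $S$ splits completely in $L_\chi$, the proportion with $\pi^eM_\chi\simeq M$ tends to
\[\frac{1}{|M|^{\nu}\,|\Aut_\Lambda(M)|}\prod_{i>\nu}(1-p^{-i}).\]
\end{theorem}

\begin{proof}
By Lemma \ref{Lshape} and the first assertion of Proposition \ref{Pfirst}, it suffices to work in the space of Section \ref{Ssampling}, conditioned on the splitting of $S$.
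This event depends only on $z(\chi)$ and its probability is bounded below, so Proposition \ref{Phigher} remains valid after conditioning.
By Propositions \ref{Pmatrix} and \ref{Pfirst}(ii), $\pi^eM_\chi\simeq\cok(A)$ with probability $1-o(1)$.

Let $d_i=\dim\pi^{i-1}M/\pi^iM$ and choose $k$ with $d_k=0$.
Then $\cok(A)\simeq M$ if and only if $r_i=d_i$ for $1\leq i\leq k$.
For $i\geq2$, adding $\pi^{i-1}T$ to $A$ changes neither $\bar A$ nor $r_1,\ldots,r_{i-1}$.
So Propositions \ref{Pfirst}(i) and \ref{Phigher} and Lemma \ref{Lmarkov} give
\[\Pr(r_1=d_1,\ldots,r_i=d_i)=\Pr(r_1=d_1,\ldots,r_{i-1}=d_{i-1})\,\lambda(d_i\,|\,d_{i-1})+o(1).\]
With the law of $r_1$ from Proposition \ref{Pfirst}, the proportion in the theorem tends to
\begin{equation}\label{Elimit}
\lambda(d_1)\prod_{i=2}^k\lambda(d_i\,|\,d_{i-1}).
\end{equation}

To evaluate (\ref{Elimit}), consider a Haar random $(l+\nu)\times l$ matrix over $\Lambda$, as in \cite{FW}.
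Its law is invariant under all translations, and the proof of Lemma \ref{Lmarkov} applies with $\CR$ and $\CC$ the sets of all rows and all columns.
So (\ref{Elimit}) is also the limit, as $l\to\infty$, of the probability that this matrix has cokernel $M$.
The number of submodules of $\Lambda^l$ with quotient $M$ is asymptotic to $|M|^l/|\Aut_\Lambda(M)|$.
The rows generate a given one of them with probability $|M|^{-l-\nu}\prod_{i=\nu+1}^{l+\nu}(1-p^{-i})$.
The product of these two quantities tends to the stated value.
\end{proof}

\begin{corollary}\label{Cjacobian}
Let $S=\emptyset$, and let $J_\chi$ be the Jacobian of the curve with function field $L_\chi$.
Then Theorem \ref{Tdistribution} holds with $M_\chi$ replaced by $J_\chi(\FF_q)\otimes_{\ZZ[\Gal(L_\chi/K)]}\Lambda$.
In particular, among the Artin--Schreier covers of ${\mathbb P}^1_{\FF_q}$ of genus $g$, with $\sigma$ a generator of the Galois group, the proportion with $(1-\sigma)J(\FF_q)[p^\infty]\simeq M$ tends to
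\[\frac1{|\Aut_{\ZZ_p[\zeta_p]}(M)|}\prod_{i\geq1}(1-p^{-i})\]
as $g\to\infty$ through the genera which occur.
\end{corollary}

\begin{proof}
If the shape is good, there is a totally ramified place of degree prime to $p$.
It gives an equivariant splitting $\Pic(L_\chi)\otimes\ZZ_p=J_\chi(\FF_q)[p^\infty]\oplus\ZZ_p$.
The second summand contributes $\Lambda/\pi$ to $M_\chi$, and this is killed by $\pi^e$.
When $n=1$, the norm element kills $J_\chi(\FF_q)$, so $J_\chi(\FF_q)[p^\infty]$ is already a $\Lambda$-module.
In that case $2g=(p-1)(N-2)$.
\end{proof}

\begin{remark}
Counting fields instead of characters gives the same limit.
Indeed, a character of good shape is surjective, and the characters with a given kernel have the same conductor and give modules with the same invariants.
When $n>1$, the ordering by conductor differs from the ordering by genus, and we make no claim about the latter.
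\end{remark}

\section{Examples for Artin--Schreier curves}\label{Sexamples}

When $n=1$, the first layer of the relation matrix can be read from an equation for the curve.

\begin{example}
Let $L_\chi$ have equation $y^p-y=f$, where the poles of $f$ have order prime to $p$ and include $P_0=\infty$.
Let $f_Q$ be the term at $Q$ in the partial fraction expansion of $f$.
Then $\bar\chi_Q$ is the character of $y^p-y=f_Q$.
With traces taken from the residue field to $\FF_p$, Lemma \ref{Lredei} gives a R\'edei matrix of the kind studied in \cite{HL}:
\[\bar A_{PQ}=\Tr f_Q(P)\quad(P\neq Q),\qquad\bar A_{QQ}=-\Tr\,(f-f_Q)(Q).\]
For the genus $2$ curve $y^2+y=t+1/t+1/(t+1)$ over $\FF_2$, this matrix is $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$.
It is invertible, so $2J(\FF_2)[2^\infty]=0$.
Indeed, the curve has three points over both $\FF_2$ and $\FF_4$, so $|J(\FF_2)|=4$, and the differences of the three ramification points generate $(\ZZ/2)^2$.
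\end{example}

\begin{example}
Let $q$ be a power of $2$ and consider the separable double covers of ${\mathbb P}^1_{\FF_q}$ of genus $g\to\infty$.
By Corollary \ref{Cjacobian}, the group $2J(\FF_q)[2^\infty]$ is isomorphic to $0$, $\ZZ/2$, $\ZZ/4$ and $(\ZZ/2)^2$ with limiting probabilities approximately $0.2888$, $0.2888$, $0.1444$ and $0.0481$.
These numbers do not depend on $q$.
\end{example}

\end{document}
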